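\documentclass[oneside,a4paper,leqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\AVR}{\mathrm{AVR}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[A soul theorem for nonnegative Ricci curvature]{A SOUL THEOREM, AND LINEARIZATION OF ISOMETRIC ACTIONS, FOR NONNEGATIVE RICCI CURVATURE AND ALMOST MAXIMAL VOLUME GROWTH}
\author{Claude}
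\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a complete $n$-manifold with nonnegative Ricci curvature whose universal cover has almost maximal volume growth. We prove that $M$ is diffeomorphic to a flat vector bundle over a closed flat $k$-manifold, that the bundle projection can be chosen harmonic and distance non-increasing, and that $M$ has volume growth of order exactly $n-k$. The classification follows from a linearization theorem: the whole isometry group of the cover is smoothly conjugate to a group of Euclidean motions.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Two classical results describe the smooth topology of open manifolds with a nonnegative curvature condition. The first is the soul theorem. A complete manifold with $\sec\ge0$ is diffeomorphic to a vector bundle over a closed submanifold (\cite{CG}), and it admits a distance non-increasing retraction onto that submanifold (\cite{Sh}), which is a Riemannian submersion (\cite{Pe}).

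The second concerns Ricci curvature. For a complete $n$-manifold $N$ with $\Ric_N\ge0$, put
$$\AVR(N)=\lim_{r\to\infty}\frac{\vol(B_r(x))}{\omega_nr^n}\in[0,1],$$
where $\omega_n$ is the volume of the unit ball in $\R^n$. All manifolds below are connected, and $n\ge2$.

\begin{definition}\label{def}
A complete $n$-manifold $N$ is \emph{$\delta$-Euclidean} if $\Ric_N\ge0$ and $\AVR(N)\ge1-\delta$.
\end{definition}

\begin{theorem}[\cite{CC1}]\label{CCthm}
There is $\delta(n)>0$ such that every $\delta(n)$-Euclidean $n$-manifold is diffeomorphic to $\R^n$.
\end{theorem}

Suppose now that only the Riemannian universal cover $\tilde M$ of $M$ is $\delta$-Euclidean. For $\delta=0$ these are exactly the complete flat manifolds. For small $\delta$, Pan \cite{Pa} proved that $\pi_1(M)$ is finitely generated and virtually abelian. Huang \cite{Hu1} proved that $M$, if not simply connected, deformation retracts onto a closed submanifold diffeomorphic to a flat manifold; see also the finite topological type theorems in \cite{Hu2}. This determines the homotopy type of $M$. To our knowledge, the diffeomorphism type has remained open. Our first main result determines it, and gives an analogue of the distance non-increasing retraction.

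\begin{theorem}\label{Soul}
There is $\delta(n)>0$ with the following property. Let $M$ be a complete $n$-manifold whose universal cover $\tilde M$ is $\delta(n)$-Euclidean. Then:

(\ref{Soul}.1) There is a harmonic diffeomorphism from $M$ onto a complete flat manifold. In particular, $M$ is diffeomorphic to a flat Euclidean vector bundle over a closed flat manifold $F$ of some dimension $k$.

(\ref{Soul}.2) The flat metric can be chosen so that the bundle projection $P:M\to F$ is harmonic and $1$-Lipschitz, and its lift $\tilde P:\tilde M\to\R^k$ is asymptotically a Riemannian submersion:
$$\lim_{r\to\infty}\frac1{\vol(B_r(p))}\int_{B_r(p)}\big|\langle\nabla\tilde P^a,\nabla\tilde P^b\rangle-\delta^{ab}\big|=0,\qquad p\in\tilde M.$$

(\ref{Soul}.3) The orbit maps $\pi_1(M)\to\tilde M$ are quasi-isometric embeddings. For $x\in M$ there is $C=C(M,x)$ such that $C^{-1}r^{n-k}\le\vol(B_r(x))\le Cr^{n-k}$ for all $r\ge1$.
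\end{theorem}

Every complete flat manifold satisfies the hypothesis, so (\ref{Soul}.1) is a complete list of the smooth manifolds that occur.

\begin{remark}
Euclidean volume growth of $\tilde M$ is not enough. The Eguchi--Hanson metric on $T^*S^2$ has $\AVR=1/2$, and there are examples with $\AVR>0$ and infinite topological type (\cite{Me}).
\end{remark}

\begin{remark}
In Theorem \ref{Soul} the cover need not contain a line, even if $k>0$. Here is a variant of Nabonnand's example \cite{Na}. For $n\ge4$ and $0<a<1/4$, consider on $\R^{n-1}\times S^1$ the metric
$$dr^2+f^2g_{S^{n-2}}+(f')^2d\theta^2,\qquad f(0)=0,\quad f'=1-a+a(1+r^2)^{-1/4}.$$
Its Ricci eigenvalues are $-(n-2)f''/f-f'''/f'$ and $-2f''/f+(n-3)(1-f'^2)/f^2$. Both are positive, since $-f''/f\ge aw/2$ and $f'''\le3aw/4$ with $w=(1+r^2)^{-5/4}$. On the cover the metric is at most the Euclidean one and has volume density at least $(1-a)^{n-1}$. Hence $\AVR\ge(1-a)^{n-1}$.
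\end{remark}

Our second main result is an equivariant form of Theorem \ref{CCthm}. The group is not assumed to be compact, discrete or compactly generated, and no model action is given in advance.

\begin{theorem}\label{Linear}
There is $\delta(n)>0$ such that every $\delta(n)$-Euclidean $n$-manifold $N$ admits a harmonic diffeomorphism $u:N\to\R^n$ with
$$u\circ g\circ u^{-1}\in\Isom(\R^n)\qquad\text{for all }g\in\Isom(N).$$
\end{theorem}

\begin{corollary}\label{Cor}
Let $M$ be as in Theorem \ref{Soul}. Then $M$ has finite topological type, a finite cover of $M$ is diffeomorphic to $T^k\times\R^{n-k}$, and $\Isom(M)$ preserves a complete flat metric on $M$.
\end{corollary}

We outline the proofs. The harmonic functions on $N$ of growth $O(r^{3/2})$ form a space of dimension $n+1$, and they give global coordinates. This step uses known techniques: three circles arguments (\cite{Di}, \cite{Xu}), and the renormalization of harmonic charts by a matrix at each scale (\cite{CJN}). Harmonic functions of almost linear growth are studied by these methods in \cite{HH}. We include proofs because we also need the quadratic case.

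The space of coordinates is canonical, so isometries act on it affinely. Letting a group act on harmonic functions of polynomial growth is an idea of Kleiner \cite{Kl}. Our coordinates need not be Lipschitz, so there is no evident invariant inner product. However, the linear part of $g$ grows at most like a small power of $d(p,gp)$. An averaging argument shows that any power below $1/2$ forces an invariant inner product. This proves Theorem \ref{Linear} and (\ref{Soul}.1).

For (\ref{Soul}.2) and (\ref{Soul}.3) we must remove the small power loss in the directions of $F$. At each scale we approximate $d(p,\cdot)^2$ by an entire solution of $\Delta h=2n$. The differences between consecutive approximations are summable, because the Bishop--Gromov ratio has finite total variation. Along an orbit, each such $h$ has a well defined quadratic part, which measures the length of translations at that scale. These lengths therefore cannot tend to zero.

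Section 1 collects the results we quote. Section 2 constructs the coordinates, and Section 3 proves Theorem \ref{Linear}. Section 4 proves Theorem \ref{Soul} and Corollary \ref{Cor}.

\section{Preliminaries}

\subsection{Harmonic functions and convergence}
Write
$$\|f\|_{x,r}^2=\frac1{\vol(B_r(x))}\int_{B_r(x)}f^2 .$$
Let $N$ be complete with $\Ric_N\ge0$. If $f$ is harmonic on $B_r(x)$, then by \cite{CY} and \cite{LS},
\begin{equation}\label{grad}
\sup_{B_{r/2}(x)}\big(|f|+r|\nabla f|\big)\le C(n)\|f\|_{x,r}.
\end{equation}
The averages over $B_r(x)$ of a bounded subharmonic function on $N$ tend to its supremum as $r\to\infty$ (\cite{Li}).

If $N$ is $\delta$-Euclidean, then $\vol(B_r(x))\ge(1-\delta)\omega_nr^n$ for all $x$ and $r$, by Bishop--Gromov. For $\delta\le1/2$, the heat kernel therefore satisfies (\cite{LY})
\begin{equation}\label{heat}
H_t(x,y)\le C(n)\,t^{-n/2}e^{-d(x,y)^2/5t}.
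\end{equation}

A \emph{flattening sequence} is a sequence of pointed $\delta_i$-Euclidean $n$-manifolds $(N_i,x_i)$ with $\delta_i\to0$. This notion is unaffected by rescaling the metrics or moving the base points.

\begin{theorem}[\cite{Co}, \cite{CC1}, \cite{CC2}, \cite{AH}]\label{Conv}
Let $(N_i,x_i)$ be a flattening sequence and let $R>0$.

(\ref{Conv}.1) $(N_i,x_i,\vol)$ converges to $(\R^n,0,\vol)$ in the pointed measured Gromov--Hausdorff sense.

(\ref{Conv}.2) If $f_i\in C^2(B_R(x_i))$, $\|f_i\|_{x_i,R}$ is bounded and $\sup|\Delta f_i|\to0$, then a subsequence converges locally uniformly to a harmonic function on $B_R(0)$.

(\ref{Conv}.3) Along a subsequence, any given harmonic function on $\R^n$ is the locally uniform limit on $B_R(0)$ of harmonic functions on $B_R(x_i)$.
\end{theorem}

\subsection{Flat manifolds}

\begin{theorem}[Bieberbach; see {\cite[Chapter 3]{Wo}}]\label{Bieb}
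Let $\Gamma\subset\Isom(\R^n)$ act freely and properly discontinuously. Then $\Gamma$ preserves an affine subspace $E$ with $E/\Gamma$ compact. A subgroup $L\cong\Z^k$ of finite index, where $k=\dim E$, acts on $E$ as a lattice of translations.
\end{theorem}

Orthogonal projection onto $E$ makes $\R^n/\Gamma$ a flat Euclidean vector bundle over $E/\Gamma$.

\section{Almost maximal volume and global harmonic coordinates}

From now on $N$ is a $\delta$-Euclidean $n$-manifold and $p\in N$. Each lemma about $N$ is asserted for $\delta\le\delta(n)$, and we decrease $\delta(n)$ finitely many times. We fix $\eps=10^{-3}$.

For $m=1,2$, let $\cH_m=\cH_m(N)$ be the space of harmonic functions on $N$ with
$$|f|\le C_f\,(1+d(p,\cdot))^{m+1/2}.$$
It does not depend on $p$ and is invariant under $\Isom(N)$. Let $\cP_m$ be the space of harmonic polynomials of degree at most $m$ on $\R^n$.

\begin{lemma}\label{Three}
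Let $\alpha\in\{\frac32,\frac74,\frac52,\frac{11}4\}$, and let $f$ be harmonic on $B_{2r}(x)$. If $\|f\|_{x,2r}\le2^\alpha\|f\|_{x,r}$, then $\|f\|_{x,r}\le2^\alpha\|f\|_{x,r/2}$.
\end{lemma}

\begin{proof}
If not, there are counterexamples along a flattening sequence, normalized by $r=1$ and $\|f_i\|_{x_i,1}=1$. Theorem \ref{Conv} gives a harmonic function $f$ on $B_2(0)$ with
$$\|f\|_{0,2}\le2^\alpha,\qquad\|f\|_{0,1}=1,\qquad\|f\|_{0,1/2}\le2^{-\alpha}.$$
Expansion in spherical harmonics gives $\|f\|_{0,s}^2=\sum_{j\ge0}a_js^{2j}$ with $a_j\ge0$. Hence
$$\sum_ja_j(2^{j-\alpha}-2^{\alpha-j})^2=4^{-\alpha}\|f\|_{0,2}^2+4^{\alpha}\|f\|_{0,1/2}^2-2\|f\|_{0,1}^2\le0.$$
Since $\alpha$ is not an integer, $f=0$, a contradiction.
\end{proof}

\begin{lemma}\label{Dim}
For $m=1,2$ we have $\dim\cH_m=\dim\cP_m$. Along a flattening sequence $(N_i,x_i)$, any $\|\cdot\|_{x_i,1}$-orthonormal bases of $\cH_m(N_i)$ subconverge locally uniformly to an orthonormal basis of $\cP_m$.
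\end{lemma}

\begin{proof}
Every $f\in\cH_m$ satisfies
\begin{equation}\label{doubling}
\|f\|_{x,2r}\le2^{m+3/4}\|f\|_{x,r}\qquad\text{for all }x\in N,\ r>0.
\end{equation}
Indeed, if this failed at $r$, then by Lemma \ref{Three} it would fail at every $2^jr$, $j\ge0$, contradicting the growth of $f$. In particular $\|\cdot\|_{x,r}$ is a norm on $\cH_m$.

By (\ref{doubling}) and Theorem \ref{Conv}, along a flattening sequence any orthonormal families in $\cH_m(N_i)$ of a fixed finite size subconverge to an orthonormal family of entire harmonic functions of growth $O(r^{m+3/4})$. These lie in $\cP_m$. Thus $\dim\cH_m\le\dim\cP_m$ for small $\delta$, and it remains to prove the reverse inequality.

On $\cP_m$ we have $\|f\|_{0,2}\le2^m\|f\|_{0,1}$. Apply (\ref{Conv}.3) with $R=3$ to a basis of $\cP_m$. Arguing by contradiction and rescaling, we see that for small $\delta$ every ball $B_{2r}(p)$ carries a space of harmonic functions of dimension $\dim\cP_m$ on which
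$$\|f\|_{p,2r}\le2^{m+1/2}\|f\|_{p,r}.$$
Let $W_j$ be such a space for $r=2^j$. By Lemma \ref{Three},
$$\|f\|_{p,2^l}\le2^{l(m+1/2)}\|f\|_{p,1}\qquad(f\in W_j,\ 0\le l\le j+1).$$
Choose $\|\cdot\|_{p,1}$-orthonormal bases of $W_j$. By (\ref{grad}), they subconverge as $j\to\infty$ to an orthonormal family in $\cH_m$.
\end{proof}

Choose a basis $1,u^1,\dots,u^n$ of $\cH_1$, and put $u=(u^1,\dots,u^n):N\to\R^n$. For $x\in N$ and $r>0$, define a Euclidean norm on $(\R^n)^*$ by
$$|\ell|^*_{x,r}=\frac{\sqrt{n+2}}{r}\,\big\|\ell\circ u-\ell(u(x))\big\|_{x,r}.$$
Let $|\cdot|_{x,r}$ be the dual norm on $\R^n$.

\begin{lemma}\label{Norms}
If $d(x,y)\le r\le s\le2r$, then

(\ref{Norms}.1) $2^{-\eps}|v|_{x,r}\le|v|_{y,s}\le2^\eps|v|_{x,r}$ for all $v\in\R^n$;

(\ref{Norms}.2) $\big|\,|u(y)-u(x)|_{x,r}-d(x,y)\big|\le\eps r$.
\end{lemma}

\begin{proof}
Both statements are invariant under rescaling $N$ and under affine changes of $u$. So if the lemma fails, there are counterexamples along a flattening sequence with $r=1$, $u_i(x_i)=0$, and $|\cdot|_{x_i,1}$ equal to the standard norm. By Lemma \ref{Dim}, $u_i$ subconverges to a linear map. This map is orthogonal, because the square of a unit linear function has mean $1/(n+2)$ on $B_1(0)$. Hence $|\cdot|_{y_i,s_i}$ converges to the standard norm and $|u_i(y_i)|-d(x_i,y_i)\to0$, a contradiction.
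\end{proof}

Iterating (\ref{Norms}.1) gives
\begin{equation}\label{scale}
(2s/r)^{-\eps}|v|_{x,r}\le|v|_{x,s}\le(2s/r)^{\eps}|v|_{x,r}\qquad(s\ge r).
\end{equation}
Together with (\ref{Norms}.2), this yields
\begin{equation}\label{lower}
|u(y)-u(x)|_{x,r}\ge(1-\eps)(2s/r)^{-\eps}s>r/2\qquad\text{if }s=d(x,y)\ge r.
\end{equation}

\begin{lemma}\label{Diffeo}
The map $u:N\to\R^n$ is a diffeomorphism.
\end{lemma}

\begin{proof}
By (\ref{lower}), $u$ is injective and proper. Suppose $\ell\circ du_x=0$ for some $\ell\ne0$. Then $|\ell|^*_{x,r}=O(r)$ as $r\to0$. But (\ref{scale}) gives $|\ell|^*_{x,r}\ge(r/2)^\eps|\ell|^*_{x,1}$ for $r\le1$, a contradiction. So $u$ is a local diffeomorphism. Its image is open and closed, hence equal to $\R^n$.
\end{proof}

\section{Linearization of the isometry group}

For $g\in\Isom(N)$, the components of $u\circ g$ lie in $\cH_1$. Hence
$$u\circ g=A_gu+b_g$$
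for a homomorphism $A:\Isom(N)\to GL(n,\R)$ and vectors $b_g\in\R^n$. The following lemma will provide an invariant inner product.

\begin{lemma}\label{Average}
Let $G$ be a group, and let $\lambda:G\to[0,\infty)$ satisfy $\lambda(gh)\le\lambda(g)+\lambda(h)$. Let $A:G\to GL(n,\R)$ be a homomorphism with $\|A_g\|\le C(1+\lambda(g))^\beta$ for some $0\le\beta<1/2$. Then $A(G)$ preserves an inner product.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{Linear}, assuming Lemma \ref{Average}]
The definition of the norms gives $|A_gv|_{gx,r}=|v|_{x,r}$. Put $\lambda(g)=d(p,gp)$ and $r=\max\{1,\lambda(g)\}$. By (\ref{Norms}.1),
$$|A_gv|_{p,r}\le2^\eps|A_gv|_{gp,r}=2^\eps|v|_{p,r}.$$
Applying (\ref{scale}) on both sides gives $|A_gv|_{p,1}\le2^\eps(2r)^{2\eps}|v|_{p,1}$. So Lemma \ref{Average} applies with $\beta=2\eps$. After a linear change of $u$, every $A_g$ is orthogonal. By Lemma \ref{Diffeo}, $u$ is the required map.
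\end{proof}

\begin{proof}[Proof of Lemma \ref{Average}]
The powers of $A_g$ and of $A_g^{-1}$ grow at most polynomially, so $|\det A_g|=1$.

Let $S\subset G$ be finite and nonempty. Define an operator on symmetric matrices by
$$T(Q)=\frac1{\#S}\sum_{s\in S}A_s^{t}QA_s .$$
A product of $j$ elements of $S$ has $\lambda=O(j)$, so $\|T^j\|=O(j^{2\beta})=o(j)$. Thus the eigenvalues of $T$ have modulus at most one, and those of modulus one have only trivial Jordan blocks. Therefore the means $\frac1J\sum_{j<J}T^j(I)$ converge to a matrix $Q$ with $T(Q)=Q$.

Each mean is a convex combination of positive definite matrices of determinant one. Since $\log\det$ is concave, each mean has determinant at least one. Hence $Q$ is positive definite. Now $Q$ is the average of the matrices $A_s^tQA_s$, all of which have determinant $\det Q$. By strict concavity of $\log\det$, they all equal $Q$.

So the space $V_S$ of symmetric matrices invariant under all $A_s$, $s\in S$, contains a positive definite element. Choose $S$ with $\dim V_S$ minimal. Then $V_{S\cup\{g\}}=V_S$ for every $g\in G$, and this element is invariant under $G$.
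\end{proof}

\section{The projection onto the soul and applications}

\subsection{Proof of Theorem \ref{Soul}}
Let $N=\tilde M$ and $\Gamma=\pi_1(M)$. By Theorem \ref{Linear}, $u$ conjugates $\Gamma$ to a group of Euclidean motions acting freely and properly discontinuously. So $u$ descends to a harmonic diffeomorphism $M\to\R^n/\Gamma$. With Theorem \ref{Bieb}, this proves (\ref{Soul}.1).

Let $E$ and $L$ be as in Theorem \ref{Bieb}, and put $F=E/\Gamma$. If $k=0$, then $\Gamma$ is trivial and the remaining assertions are immediate, so assume $k\ge1$. Translate $u$ so that $0\in E$, and take $p=u^{-1}(0)$. We identify $L$ with a lattice in $E$ by $\gamma\mapsto u(\gamma p)$. Write $B_R=B_R(p)$ and $|\cdot|_R=|\cdot|_{p,R}$. Expressing $\gamma$ in a basis of $L$ gives
\begin{equation}\label{upper}
d(p,\gamma p)\le C|\gamma|_1\qquad(\gamma\in L).
\end{equation}
In this section, the constants $c$ and $C$ may depend on $M$. The key estimate improves (\ref{scale}) along $E$.

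\begin{lemma}\label{Key}
There is $c>0$ such that $|v|_R\ge c|v|_1$ for all $v\in E$ and all $R\ge1$.
\end{lemma}

\begin{proof}[Proof of (\ref{Soul}.2) and (\ref{Soul}.3), assuming Lemma \ref{Key}]
Let $\cL\subset(\R^n)^*$ consist of those $\ell$ for which $\ell\circ u$ is Lipschitz. We claim that restriction $\cL\to E^*$ is onto. By Lemma \ref{Key}, any $\ell_0\in E^*$ has extensions $\ell_R$ with $|\ell_R|^*_{p,R}\le C$ for all $R\ge1$. By (\ref{grad}), $|\nabla(\ell_R\circ u)|\le C$ on $B_{R/2}$. Since $du_p$ is invertible, the $\ell_R$ are bounded. A subsequential limit as $R\to\infty$ lies in $\cL$ and extends $\ell_0$.

Give $\cL$ the norm $\|\ell\|=\sup_N|\nabla(\ell\circ u)|$, as in \cite{LT}. It is invariant under the $A_g$. The function $|\nabla(\ell\circ u)|^2$ is bounded, and it is subharmonic by Bochner's formula. Hence
\begin{equation}\label{mean}
\|\ell\|^2=\lim_{r\to\infty}\frac1{\vol(B_r)}\int_{B_r}|\nabla(\ell\circ u)|^2 ,
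\end{equation}
so the norm is Euclidean. Let $W\subset\cL$ be the orthogonal complement of the kernel of $\cL\to E^*$, and let $E'\subset\R^n$ be the annihilator of $W$. Then $\R^n=E\oplus E'$. For $g\in\Gamma$, the map $A_g$ preserves both summands, and $b_g\in E$.

Give $E$ the norm dual to that of $W\cong E^*$, keep the old inner product on $E'$, and declare $E\perp E'$. This Euclidean metric is still $\Gamma$-invariant, and $u$ is still harmonic. Let $\tilde P$ be $u$ followed by the projection onto $E$. It is harmonic and descends to the bundle projection $P:M\to F$.

For every unit $\ell\in W$, the function $1-|\nabla(\ell\circ\tilde P)|^2$ is nonnegative, so $P$ is $1$-Lipschitz. By (\ref{mean}), the averages of this function tend to zero. Polarization now gives (\ref{Soul}.2).

If $\gamma\in L$ and $s=d(p,\gamma p)\ge1$, then (\ref{Norms}.2) and Lemma \ref{Key} give
$$(1+\eps)s\ge|\gamma|_s\ge c|\gamma|_1.$$
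With (\ref{upper}) and $[\Gamma:L]<\infty$, this shows that the orbit map is a quasi-isometric embedding. In particular,
$$\nu(r)=\#\{\gamma\in\Gamma:d(p,\gamma p)<r\}$$
is comparable to $r^k$ for $r\ge1$. Let $\bar p\in M$ be the image of $p$. Tiling $N$ by the translates of the Dirichlet domain of $p$, we get
$$\nu(r)\,\vol(B_r(\bar p))\le\vol(B_{2r}),\qquad\vol(B_r)\le\nu(2r)\,\vol(B_r(\bar p)).$$
This proves (\ref{Soul}.3) at $\bar p$, and hence at every point.
\end{proof}

\subsection{Entire approximations of the squared distance}

\begin{lemma}\label{Poisson}
There is a smooth function $h_*$ on $N$ with $\Delta h_*=2n$ and $|h_*|\le C(1+d(p,\cdot))^{5/2}$.
\end{lemma}

\begin{proof}
The product $N\times\R$ is a $\delta$-Euclidean $(n+1)$-manifold. Apply Lemma \ref{Dim} in dimension $n+1$, approximating a harmonic quadratic polynomial that is not affine on the limit of the line $\{p\}\times\R$. For small $\delta$ we obtain $f\in\cH_2(N\times\R)$ with
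$$f(p,1)+f(p,-1)-2f(p,0)\ne0.$$
Let $s$ be the coordinate on $\R$. By (\ref{grad}), the harmonic functions $\partial_sf$ and $\partial_s^2f$ have growth $O(r^{3/2})$ and $O(r^{1/2})$. By (\ref{grad}) once more, $\partial_s^2f$ is constant, and this constant is not zero. Since $\Delta_Nf=-\partial_s^2f$, a multiple of $f(\cdot,0)$ has the required properties.
\end{proof}

The next lemma is a compactness argument of the type introduced in \cite{AL}.

\begin{lemma}\label{Decay}
There are $\Lambda\ge4$ and $K>0$, depending only on $n$, such that for every $R>0$ and $f\in C^2(N)$,
$$\inf_{q\in\cH_2}\ \sup_{B_{R/\Lambda}}|f-q|\le\Lambda^{-11/4}\Big(\sup_{B_R}|f|+KR^2\sup_{B_R}|\Delta f|\Big).$$
\end{lemma}

\begin{proof}
A harmonic function on $B_1(0)\subset\R^n$ bounded by $1$ differs from its second order Taylor polynomial by at most $C(n)\Lambda^{-3}$ on $B_{1/\Lambda}(0)$. This polynomial lies in $\cP_2$. Fix $\Lambda$ with $C(n)\Lambda^{-3}\le\frac12\Lambda^{-11/4}$.

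If no $K$ and $\delta$ work, there are counterexamples $f_i$ along a flattening sequence with $K=i$ and $R=1$, normalized so that the expression in parentheses equals $1$. By (\ref{Conv}.2), they subconverge to a harmonic function bounded by $1$. By Lemma \ref{Dim}, its Taylor polynomial is a subsequential limit of functions $q_i\in\cH_2(N_i)$. These contradict the choice of $f_i$.
\end{proof}

Put $\rho=d(p,\cdot)^2$ and $R_j=\Lambda^j$ for $j\ge0$.

\begin{lemma}\label{Summable}
There are functions $h_j\in h_*+\cH_2$ such that

(\ref{Summable}.1) $\sup_{B_{R_j}}|h_j-\rho|\le2\eps R_j^2$ for all large $j$;

(\ref{Summable}.2) the numbers $e_j=R_j^{-2}\sup_{B_{R_j}}|h_{j+1}-h_j|$ satisfy $\sum_je_j<\infty$.
\end{lemma}

\begin{proof}
By Laplacian comparison, $\mu=2n\,\vol-\Delta\rho$ is a nonnegative Radon measure. Let $V(r)=\vol(B_r)$. Testing against radial cut-off functions gives, for almost every $r$,
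$$\mu(B_r)=2nV(r)-2rV'(r)=-2r^{n+1}\big(r^{-n}V(r)\big)'.$$
By Fubini's theorem and Bishop--Gromov,
\begin{equation}\label{dini}
\int_N\rho^{-n/2}\,d\mu=n\int_0^\infty\frac{\mu(B_r)}{r^{n+1}}\,dr\le2n\omega_n .
\end{equation}

We smooth $\rho$ by the heat flow. Put $\rho_t=e^{t\Delta}\rho-2nt$ and $\mu_t(x)=\int H_t(x,y)\,d\mu(y)\ge0$. The Gaussian decay of the heat kernel and its gradient justifies integration by parts, which gives
$$\Delta\rho_t=2n-\mu_t,\qquad\partial_t\rho_t=-\mu_t .$$
In particular $\rho_t(p)\le0$. The same argument at any point $x$ shows that $\int d(x,y)^2H_t(x,y)\,dy\le2nt$. Since $|\rho(y)-\rho(x)|\le2d(p,x)d(x,y)+d(x,y)^2$, it follows that
$$|\rho_t(x)-\rho(x)|\le2d(p,x)\sqrt{2nt}+4nt .$$
So we can fix $\theta=\theta(n)>0$ such that, with $t_j=\theta R_j^2$ and $f_j=\rho_{t_j}$,
\begin{equation}\label{close}
|f_j-\rho|\le\eps R_j^2\quad\text{on }B_{R_j}.
\end{equation}

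Let $m_j$ be the supremum of $\mu_t(x)$ over $x\in B_{R_{j+1}}$ and $t\in[t_j,t_{j+1}]$. By (\ref{heat}),
$$m_j\le CR_j^{-n}\int_Ne^{-\rho/(CR_j^2)}\,d\mu .$$
Since $\sum_jR_j^{-n}e^{-\rho/(CR_j^2)}\le C'\rho^{-n/2}$, inequality (\ref{dini}) gives $\sum_jm_j<\infty$.

Choose $h_j$ in the finite dimensional affine space $h_*+\cH_2$ to minimize
$$D_j=R_j^{-2}\sup_{B_{R_j}}|f_j-h_j|.$$
On $B_{R_{j+1}}$ we have $|\Delta(f_{j+1}-h_{j+1})|\le m_j$ and $|f_{j+1}-f_j|\le t_{j+1}m_j$. Applying Lemma \ref{Decay} to $f_{j+1}-h_{j+1}$ with $R=R_{j+1}$, we obtain
$$D_j\le\Lambda^{-3/4}D_{j+1}+Cm_j .$$
Comparison with $h_*$ shows that $D_i=O(\Lambda^{i/2})$, so $\Lambda^{-3i/4}D_i\to0$. Iterating the last inequality therefore gives
$$D_j\le C\sum_{i\ge j}\Lambda^{-3(i-j)/4}m_i ,$$
and $\sum_jD_j<\infty$. Now (\ref{Summable}.1) follows from (\ref{close}), and (\ref{Summable}.2) follows from $e_j\le D_j+\Lambda^2D_{j+1}+Cm_j$.
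\end{proof}

\subsection{Proof of Lemma \ref{Key}}
The finite dimensional space $\mathcal V=\R h_*+\cH_2$ is invariant under isometries, because $h_*\circ g-h_*\in\cH_2$. We use this to attach to each of its elements a quadratic form that does not depend on the scale.

\begin{lemma}\label{Form}
There are a linear map $h\mapsto Q_h$ from $\mathcal V$ to the quadratic forms on $E$, and a number $R_*$, with the following property. Let $R\ge R_*$, $h\in\mathcal V$ and $\eta\ge0$, and let $q$ be a quadratic form on $E$. If
$$|h(\gamma p)-q(\gamma)|\le\eta R^2\qquad\text{for all }\gamma\in L\text{ with }|\gamma|_R\le R/2,$$
then $|Q_h(v)-q(v)|\le100\,\eta\,|v|_R^2$ for all $v\in E$.
\end{lemma}

\begin{proof}
Put $\hat h(\gamma)=h(\gamma p)$. The complex span of the functions $\hat h$, $h\in\mathcal V$, is a finite dimensional space of functions on $L$, invariant under the translations $S_\gamma$, $\gamma\in L$. By (\ref{upper}), its elements are $O(|\gamma|_1^{5/2})$.

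Decompose this space into joint generalized eigenspaces of the translations. The summand belonging to a character $\chi:L\to\mathbb C^*$ consists of functions $\chi\cdot\psi$ with $\psi$ a polynomial, and it contains $\chi$. The growth bound forces $|\chi|=1$ and $\deg\psi\le2$. Let $Q_h$ be the homogeneous quadratic part of the component of $\hat h$ belonging to $\chi=1$. It is real and depends linearly on $h$.

For each of the finitely many characters $\chi\ne1$ that occur, choose $\gamma_\chi$ with $\chi(\gamma_\chi)\ne1$, and put
$$T_0=\prod_{\chi\ne1}\Big(\frac{S_{\gamma_\chi}-\chi(\gamma_\chi)}{1-\chi(\gamma_\chi)}\Big)^3 .$$
This is a finite linear combination of translations. It annihilates the components with $\chi\ne1$, and its coefficients have sum $1$. Thus $T_0-\mathrm{id}$ is a linear combination of operators $S_\gamma-\mathrm{id}$.

Let $T_1$ be the average of the translations over a cube in $L\cong\Z^k$. As the cube grows, the coefficients of $(T_0-\mathrm{id})T_1$ tend to zero in $\ell^1$. Fix a cube so large that the coefficients of $T=T_0T_1$ have $\ell^1$-norm at most $2$. Their sum is still $1$, so $\psi=T(\hat h-q)$ is a polynomial of degree at most two with quadratic part $b=Q_h-q$.

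By (\ref{scale}), $|v|_R\le(2R)^\eps|v|_1$. So there is $R_*$ such that, for $R\ge R_*$ and in the norm $|\cdot|_R$, the translations occurring in $T$ have length at most $R/6$ and $L$ is $R/100$-dense in $E$. For $\gamma\in L$ with $|\gamma|_R\le R/3$, the hypothesis then gives $|\psi(\gamma)|\le2\eta R^2$. Hence
$$|b(\gamma)|=\tfrac12|\psi(\gamma)+\psi(-\gamma)-2\psi(0)|\le4\eta R^2 .$$
Let $a$ be the maximum of $|b(v)|/|v|_R^2$, attained at a vector with $|v|_R=R/4$. Choose $\gamma\in L$ with $|v-\gamma|_R\le R/100$. Then
$$\frac{aR^2}{16}=|b(v)|\le|b(\gamma)|+a\,|v-\gamma|_R\,|v+\gamma|_R\le4\eta R^2+\frac{aR^2}{100},$$
so $a\le100\eta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Key}]
Let $j$ be large, $R=R_j$ and $Q_j=Q_{h_j}$. If $\gamma\in L$ and $|\gamma|_R\le R/2$, then $\gamma p\in B_R$ by (\ref{lower}). For such $\gamma$, (\ref{Norms}.2) gives $\big|\rho(\gamma p)-|\gamma|_R^2\big|\le2\eps R^2$. By (\ref{Summable}.1), Lemma \ref{Form} applies with $h=h_j$, $q=|\cdot|_R^2$ and $\eta=4\eps$. Since $400\eps<1/2$,
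\begin{equation}\label{compare}
\tfrac12|v|_{R_j}^2\le Q_j(v)\le\tfrac32|v|_{R_j}^2\qquad(v\in E).
\end{equation}
Apply Lemma \ref{Form} again, with $h=h_{j+1}-h_j$, $q=0$ and $\eta=e_j$. Using (\ref{compare}), we get
$$Q_{j+1}(v)\ge Q_j(v)-100e_j|v|_{R_j}^2\ge(1-200e_j)\,Q_j(v).$$
By (\ref{Summable}.2), there is a large $j_0$ with $\sum_{j\ge j_0}200e_j\le1/2$. Then $Q_j\ge\frac12Q_{j_0}$ for all $j\ge j_0$. By (\ref{compare}), $|v|_{R_j}^2\ge\frac16|v|_{R_{j_0}}^2$ for these $j$. Inequality (\ref{scale}) covers the radii between consecutive $R_j$ and those in $[1,R_{j_0}]$.
\end{proof}

This completes the proof of Theorem \ref{Soul}.

\subsection{Proof of Corollary \ref{Cor}}
By (\ref{Soul}.1), $M$ is the interior of a compact disc bundle, so it has finite topological type.

The closure of the image of $L$ in $O(E^\perp)$ is a compact abelian Lie group. A subgroup $L'\subset L$ of finite index maps into its identity component, which is a torus. The homomorphism from $L'$ to this torus extends to a Lie group homomorphism $\sigma$ defined on $E$. The map $(v,w)\mapsto(v,\sigma(v)^{-1}w)$ on $E\times E^\perp$ induces a diffeomorphism $\R^n/L'\to(E/L')\times\R^{n-k}$.

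Finally, every isometry of $M$ lifts to an isometry of $\tilde M$. So it preserves the flat metric on $M$ induced by the map $u$ of Theorem \ref{Linear}. \qed

\end{document}
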